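\documentclass{amsart}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\G}{\Gamma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\ov}{\overline}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\E}{\mathcal E}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\pr}{pr}
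\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\supp}{supp}

\title{Quantum limits near the walls of the Weyl chamber}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider joint eigenfunctions on an arbitrary compact irreducible locally symmetric space $\G\backslash G/K$ of higher rank whose spectral parameters stay at bounded distance from the walls of the Weyl chamber. This includes all non-tempered eigenfunctions. We prove that each of their quantum limits lifts to a multiple of the Haar measure plus a measure carried by compact orbits of proper reductive subgroups of a specific kind. Quantum unique ergodicity follows whenever there are no such orbits. No Hecke operators are used. The proof combines an operator-valued microlocal lift with a measure rigidity theorem that has no entropy hypothesis.
\end{abstract}
\maketitle

\section{Introduction}
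The quantum unique ergodicity conjecture of Rudnick and Sarnak \cite{RS94} predicts that Laplace eigenfunctions on a compact negatively curved manifold equidistribute at high energy. Silberman and Venkatesh \cite{SV07} posed the corresponding problem for joint eigenfunctions on locally symmetric spaces of higher rank. When the spectral parameters go to infinity in a regular direction, they lifted every limit measure to an invariant measure of the Weyl chamber flow. Such measures are expected to be rigid, and this is known in many cases under a positive entropy hypothesis \cite{EKL06}.

Near the walls of the Weyl chamber this source of rigidity is lost. The lift constructed there by Silberman \cite{Sil15} is only invariant under a subtorus. This may be a one-parameter group, which has a wealth of fractal invariant measures. For simple groups, and without Hecke operators, we know of no earlier classification of the limits in this regime. In this article we show that all ergodic components which do not lie on compact orbits of proper subgroups are Haar measure. The result holds for all groups, all irreducible cocompact lattices and all walls.

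Our setting is the following. Let $G=KAN$ be a connected semisimple Lie group of real rank at least two, with trivial center and no compact factors, and let $\G\leq G$ be an irreducible cocompact lattice. We write $\X=\G\backslash G$ and $\Y=\G\backslash G/K$, and $\vol$ denotes the Haar probability measure on either space. Let $\Sigma\subseteq\mf a^*$ be the set of restricted roots, with simple system $\Pi$ and Weyl group $W$. A joint eigenfunction on $\Y$ of the $G$-invariant differential operators has a spectral parameter $\lambda\in\mf a_\C^*/W$, and it is called tempered if $\Re\lambda=0$.

A sequence $(\psi_j)$ of $L^2$-normalized joint eigenfunctions is \emph{near the walls} if its parameters satisfy
\[
 \|\lambda_j\|\to\infty\qquad\text{and}\qquad \sup_j\,\min_{\alpha\in\Sigma}|\langle\Im\lambda_j,\alpha\rangle|<\infty .
\]
The second condition is automatic for non-tempered eigenfunctions (see Proposition~\ref{prop:dkv}). A \emph{quantum limit} is a weak-$*$ accumulation point of the measures $|\psi_j|^2\vol$. Choose $\Im\lambda_j$ in the closed positive chamber. We say that the sequence has \emph{type} $\Pi_0$, where $\emptyset\neq\Pi_0\subsetneq\Pi$, if $\langle\Im\lambda_j,\alpha\rangle$ is bounded for $\alpha\in\Pi_0$ and tends to infinity for the other simple roots. Every sequence near the walls has a subsequence of some type. The type determines the group $A_L=\exp\bigcap_{\alpha\in\Pi_0}\ker\alpha$, its centralizer $L$, and the product $L_0$ of the non-compact simple factors of $L$.

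The first result describes the quantum limits.
\begin{theorem}\label{thm:limits}
Every quantum limit of a sequence of type $\Pi_0$ is the projection to $\Y$ of an $A_L$-invariant probability measure
\[
 \mu=c\vol+\mu_{\mathrm{exc}},\qquad 0\leq c\leq1,
\]
on $\X$. Here $\mu_{\mathrm{exc}}$ is carried by compact orbits of proper reductive subgroups of $G$, each of which contains $A_L$ and a subgroup of $L_0$ locally isomorphic to $SL_2(\R)$.
\end{theorem}

The second result lists consequences on $\Y$ itself. Totally geodesic subspaces are allowed to be immersed.
\begin{theorem}\label{thm:que}
Let $(\psi_j)$ be near the walls.
\begin{enumerate}[(i)]
\item If every proper compact totally geodesic subspace of $\Y$ is flat or of rank one, then $|\psi_j|^2\vol\to\vol$.
\item The same conclusion holds if $G$ has a factor $PSL_2(\R)$ on which $\lambda_j$ stays bounded.
\item If $G$ is split and the sequence has a type consisting of one root, then every quantum limit is a multiple of $\vol$ plus a measure carried by countably many proper compact totally geodesic subspaces, which are non-flat and have the same rank as $\Y$.
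\end{enumerate}
\end{theorem}
For the split groups of rank two, part (iii) describes all quantum limits near the walls on all compact irreducible quotients. For $G=SL_3(\R)$ the subspaces in question are locally $\mathbb H^2\times\R$. We do not decide whether $\mu_{\mathrm{exc}}$ can be non-zero when such orbits exist.

Both theorems rest on the following rigidity statement, in which $A_L$ may be one-dimensional and nothing is assumed about entropy.
\begin{theorem}\label{thm:rigidity}
Let $L_1$ be a simple factor of $L_0$, and let $(\sigma,\mc H_\sigma)$ be an irreducible unitary representation of $L_1$ with a spherical unit vector $v$. Let $\Phi\colon C(\X)\to B(\mc H_\sigma)$ be linear, positive, unital and $L_1$-equivariant. If the measure $\mu(u)=\langle\Phi(u)v,v\rangle$ is $A_L$-invariant, then it has the form described in Theorem~\ref{thm:limits}.
\end{theorem}
A more precise version of Theorem~\ref{thm:rigidity} is given in Theorem~\ref{thm:main}.

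\medskip
\textbf{Methods and related work.}

We first replace $\psi_j$ by its boundary value, which is a $\G$-invariant distribution vector in a principal series representation. This is the correspondence with horocyclically invariant distributions of Hilgert, Weich and Wolf \cite{HWW23}, based on the Poisson transform \cite{KKMOOT}. In the limit the boundary values yield a map $\Phi$ as in Theorem~\ref{thm:rigidity}. The construction refines the lifts of Zelditch \cite{Zel87}, Silberman and Venkatesh \cite{SV07}, and Silberman \cite{Sil15} by keeping track of the action of $L_0$.

We then let $L_1$ act on the space of ergodic components of $\mu$, and we distinguish two cases according to the algebraic hull of this action in the sense of Zimmer \cite{Zim84}. If the hull lies in a proper parabolic subgroup, a commutator identity of Rellich type (compare \cite{DG92}) produces a unipotent invariance. Otherwise we run a reversible random walk on the space of ergodic components and obtain either a unipotent invariance or concentration on an orbit of a centralizer. Ratner's theorems finish the proof in both cases.

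The steps of the walk are not independent, so the theorems of Benoist and Quint \cite{BQ11} cannot be quoted. We do use their idea of comparing two branches of a walk. We combine it with the martingale argument of Furstenberg \cite{Fur63} and Guivarc'h and Raugi \cite{GR85}, and with the way Einsiedler and Katok \cite{EK05} compare leafwise measures. In the last step we average over scales, as in Hochman's work on tangent distributions \cite{Hoc10}.

The closest earlier results without Hecke operators are the following two. Anantharaman and Silberman \cite{AS13} proved that quantum limits in regular directions have a Haar component on compact quotients of $SL_3(\R)$ and on quotients of $SL_n(\R)$ associated with division algebras. Brooks and Lindenstrauss \cite{BL14} proved equidistribution on irreducible quotients of $\mathbb H^2\times\mathbb H^2$ when one eigenvalue stays bounded. They also allow quasimodes, and for eigenfunctions their theorem is the first case of Theorem~\ref{thm:que}(ii). The principle that an eigenfunction forces recurrence along a commuting action is due to Lindenstrauss \cite{Lin06}. Unlike \cite{Lin06,BL14}, we need neither a Diophantine entropy bound nor the low entropy method.

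\section{Preliminaries}

\subsection{Levi subgroups}\label{sec:notation}
Lie algebras are denoted by German letters. Let $\theta$ be the Cartan involution, $M=Z_K(A)$, and $\rho$ the half sum of the positive roots $\Sigma^+$ with multiplicities. The Killing form $\langle\cdot,\cdot\rangle$ identifies $\mf g$ and $\mf a$ with their duals. We regard $G$ as the identity component of $\operatorname{Aut}(\mf g)$, and this gives meaning to algebraic subgroups. We write $(g\cdot u)(x)=u(xg)$ for functions on $\X$, and $\nu g$ for the image of a measure $\nu$ under $x\mapsto xg$.

Fix $\emptyset\neq\Pi_0\subsetneq\Pi$. Let $\Sigma_0$ be the set of roots in the span of $\Pi_0$, with Weyl group $W_0$. Let $Q=LN_Q$ be the standard parabolic subgroup with Levi factor $L$. With $K_L=K\cap L$ and $K_0=K\cap L_0$ we have $K_L=K_0M$. We also fix a simple factor $L_1$ of $L_0$.

Choose $X_0\in\mf a_L$ such that every integral combination of roots vanishing at $X_0$ vanishes on $\mf a_L$, and put $a_t=\exp(tX_0)$. Let $U^\pm$ be the unipotent groups corresponding to the positive and the negative eigenvalues of $\ad X_0$. Let $\E$ be the Polish space of ergodic $a_t$-invariant probability measures on $\X$. The group $L$ acts on $\E$, and $\vol\in\E$ by Moore's theorem. Poincar\'e recurrence has the following consequence.
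\begin{itemize}
\item[(R)] Let $w$ be a measurable map from $\X$ to a tensor power of $\mf g$, to its quotient by $\pm1$, or to its projective space. If $w(xa_t)=\Ad(a_{-t})w(x)$, then $w(x)$ is fixed by $A_L$ almost everywhere for every $a_t$-invariant probability measure.
\end{itemize}

\subsection{Principal series and Poisson transform}
For $\lambda\in\mf a_\C^*$ let $\pi_\lambda$ be the left regular representation on the smooth functions on $G$ with $\varphi(gman)=a^{-\lambda-\rho}\varphi(g)$. We identify this space with $C^\infty(K/M)$. The Poisson transform of a distribution $T$ on $K/M$ is $\mc P_\lambda T(g)=\langle T,\pi_\lambda(g)1\rangle$. It intertwines $\pi_{-\lambda}$ with the joint eigenspace of parameter $\lambda$.

\begin{proposition}[{\cite{DKV79}, see also \cite[Section 4]{HWW23}}]\label{prop:dkv}
The parameter $\lambda$ of a joint eigenfunction on $\Y$ satisfies $\|\Re\lambda\|\leq\|\rho\|$ and $w\lambda=-\ov\lambda$ for some $w\in W$. In particular, $\Im\lambda$ lies on a wall if $\Re\lambda\neq0$.
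\end{proposition}

\begin{proposition}[{\cite{KKMOOT}, \cite[Sections 2 and 3]{HWW23}}]\label{prop:poisson}
Assume that $2\langle\lambda,\alpha\rangle/\langle\alpha,\alpha\rangle$ is not a negative integer for any $\alpha\in\Sigma^+$. Then $\mc P_\lambda$ is injective, and it maps the $K$-finite functions onto the $K$-finite joint eigenfunctions. Every joint eigenfunction $\psi$ on $\Y$ with parameter $\lambda$ is the Poisson transform of a $\G$-invariant distribution vector $T$.
\end{proposition}
Injectivity means that $1$ generates the $(\mf g,K)$-module of $\pi_\lambda$. In the situation of the proposition we put
\[
 \psi[\varphi](\G g)=\langle T,\pi_\lambda(g)\varphi\rangle .
\]
This defines a continuous $G$-map $C^\infty(K/M)\to C^\infty(\X)$ with $\psi[1]=\psi$.

\subsection{Covariant systems}\label{sec:cov}
Let $H\leq L_1$ be closed and let $\mc Z$ be a standard Borel right $L_1$-space. An \emph{$H$-system over $\mc Z$} is a unitary representation $\tau$ of $H$ on a separable Hilbert space, together with a projection-valued measure $\mathsf P$ on $\mc Z$ such that $\tau(h)\mathsf P(B)\tau(h)^{-1}=\mathsf P(Bh^{-1})$. The null sets of $\mathsf P$ define an $H$-invariant measure class. We use the following standard facts (see \cite{Mac58} for the last three).
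\begin{itemize}
\item By Stinespring's construction, a map $\Phi$ as in Theorem~\ref{thm:rigidity} is the compression of an $L_1$-system over $\X$ to a subrepresentation $\sigma$.
\item Systems can be induced to larger subgroups of $L_1$.
\item If there is an equivariant measurable map $\mc Z\to H'\backslash H$, defined almost everywhere, then the system is induced from an $H'$-system over $\mc Z$.
\item Every system is a direct integral of systems with ergodic measure class.
\end{itemize}

\subsection{Leafwise measures}
Let $V\leq U^\pm$ be a connected subgroup normalized by $a_t$, and let $\nu\in\E$. The leafwise measures $\nu_x^V$ are Radon measures on $V$, defined up to a scalar, which describe $\nu$ along the orbits $xV$ (see \cite[Section 6]{EL10}). They can be chosen measurably in $(\nu,V,x)$, and they have the following properties.
\begin{enumerate}[(L1)]
\item On a conull set we have $e\in\supp\nu_x^V$, and $\nu^V_{xv}\propto v^{-1}\nu_x^V$ whenever $x$ and $xv$ both lie in that set.
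\item If $B$ is $\nu$-null, then $\{v\mid xv\in B\}$ is $\nu_x^V$-null for almost every $x$.
\item For $g\in L$ the measure $(\nu g)_{xg}^{g^{-1}Vg}$ is proportional to $g^{-1}\nu_x^Vg$ for almost every $x$.
\item If almost all $\nu_x^V$ are right invariant under a connected subgroup $J\leq V$, then $\nu$ is $J$-invariant.
\end{enumerate}
The next lemma is well known (compare \cite{EK05}).
\begin{lemma}\label{la:projective}
Suppose that $J_x=\{v\in V\mid v\nu_x^V\propto\nu_x^V\}$ is non-trivial on a set of positive measure. Then $\nu$ is invariant under a non-trivial connected subgroup of $V$.
\end{lemma}
\begin{proof}
The group $J_x$ is closed and $J_{xa_t}=a_{-t}J_xa_t$. If it were discrete and non-trivial, then its shortest element would tend to $e$ along one half of the orbit of $x$, which contradicts recurrence. By (R) and ergodicity, the identity component of $J_x$ is almost everywhere equal to a fixed group $J\neq\{e\}$. The proportionality factor gives a linear form on $\mf j$ which transforms under $\Ad(a_t)$, so it vanishes by recurrence. By (L1) and (L2) the measure $\nu_x^V$ is carried by the normalizer of $J$. Its left $J$-invariance therefore implies right $J$-invariance, and (L4) applies.
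\end{proof}

\subsection{Entropy of random translations}
Let $T$ be an invertible ergodic transformation of a standard probability space $(\Omega,\mathbf P)$. Let $l_n(\omega)\in G$ be a cocycle with $l_1$ bounded, and let $\nu_\omega$ be probability measures on $\X$ with $\nu_{T\omega}=\nu_\omega l_1(\omega)$. The \emph{fiber entropy} is the supremum, over finite partitions $\mc Q$ of $\X$, of the almost sure limit of $\frac1n\mathrm H_{\nu_\omega}(\bigvee_{m\leq n}\mc Ql_m^{-1})$. The stable manifolds are the orbits of $\exp\mf g^{<0}(\omega)$, where $\mf g^{<0}(\omega)$ consists of the vectors that are contracted exponentially by $\Ad(l_n^{-1})$. We need one consequence of the Ledrappier--Young formula \cite{LY85}, which was extended to random diffeomorphisms in \cite{BaLi98,QQX03}.
\begin{proposition}\label{prop:LY}
If the conditional measures of almost every $\nu_\omega$ on the stable manifolds are atomic, then the fiber entropy is zero.
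\end{proposition}

\subsection{Unipotent orbits}
Let $\mc F$ be the set of closed connected subgroups $F\neq\{e\}$ such that $F\cap\G$ is a lattice in $F$ and the unipotent one-parameter subgroups of $F$ generate a group that acts ergodically on $(F\cap\G)\backslash F$. Let $N^1(F)$ be the group of those elements which normalize $F$ and preserve its Haar measure. The set $\mc F$ is countable and $\G N^1(F)$ is closed \cite{Rat91a,DM93}. By irreducibility, $N^1(F)\neq G$ if $F\neq G$.

Let $J\neq\{e\}$ be generated by unipotent one-parameter subgroups. By Ratner's theorems \cite{Rat91a,Rat91b}, the closure of $xJ$ for $x=\G g$ is an orbit $xF_x$ with $J\leq F_x$ and $gF_xg^{-1}\in\mc F$. Moreover, every ergodic $J$-invariant probability measure is the homogeneous measure on such an orbit.
\begin{lemma}\label{la:ratner}
Let $\mu$ be a probability measure invariant under $a_t$ and $J$, where $a_t$ normalizes $J$. Then $A_L\leq N^1(F_x)$ almost everywhere. If $F_x=G$ almost everywhere, then $\mu=\vol$.
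\end{lemma}
\begin{proof}
Apply (R) to the vector in $\bigwedge^{\dim F_x}\mf f_x$, defined up to sign, for which $xF_x$ has volume one. The second claim follows by decomposing $\mu$ into $J$-ergodic components.
\end{proof}

\begin{definition}
The \emph{exceptional set} $\mc S\subseteq\X$ consists of the points $\G g$ for which there is $F\in\mc F\setminus\{G\}$ such that $g^{-1}N^1(F)g$ contains $A_L$ and a non-trivial unipotent one-parameter subgroup of $L_1$.
\end{definition}
The set $\mc S$ is $\sigma$-compact and invariant under $L_1A_L$.

\begin{lemma}\label{la:reductive}
Every point $x=\G g\in\mc S$ has a compact orbit under a proper reductive algebraic subgroup $R$ that contains $A_L$ and a subgroup of $L_1$ locally isomorphic to $SL_2(\R)$. The group $gRg^{-1}$ belongs to a countable family that depends only on $\G$.
\end{lemma}
\begin{proof}
Let $R_F\leq N^1(F)$ be the Zariski closure of $\G\cap N^1(F)$, and put $R=g^{-1}R_Fg$. Then $xR$ is compact. By the Borel density theorem, $R_F$ contains all unipotent and all $\R$-diagonalizable one-parameter subgroups of $N^1(F)$. The lattice $\G$ is arithmetic \cite{Mar91} and cocompact. It therefore comes from an anisotropic $\mathbb Q$-group, and all $\mathbb Q$-subgroups of such a group are reductive. Hence $R$ is reductive. So is $R\cap L=Z_R(A_L)$, and so is its normal subgroup $R\cap L_1$, at least on the level of identity components. Since $R\cap L_1$ contains a unipotent one-parameter subgroup, the Jacobson--Morozov theorem gives the claim.
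\end{proof}

\section{The microlocal lift near the walls}
In this section $(\psi_j)$ has type $\Pi_0$ and $|\psi_j|^2\vol$ converges. We pass to subsequences freely.

\subsection{Boundary values}
For large $j$ the stabilizer of $\Im\lambda_j$ in $W$ lies in $W_0$. Proposition~\ref{prop:dkv} thus gives $w\in W_0$ with $w\lambda_j=-\ov\lambda_j$, and $\Re\lambda_j=\frac12(1-w)\Re\lambda_j$ lies in the span of $\Pi_0$. After applying an element of $W_0$ we may assume that
\[
 \lambda_j=\eta_j+i\xi_j,\qquad \eta_j\to\eta\ \text{ in }\operatorname{span}_\C\Pi_0,\qquad \xi_j\in\mf a_L,
\]
where $\Re\eta_j$ is dominant for $\Pi_0$, $-\ov\eta_j\in W_0\eta_j$, and
\begin{equation}\label{eq:large}
 \alpha(\xi_j)\to+\infty\qquad\text{for all }\alpha\in\Sigma^+\setminus\Sigma_0 .
\end{equation}
Proposition~\ref{prop:poisson} applies to $\lambda_j$, so the functions $\psi_j[\varphi]$ are defined.

Let $\mc B=G/Q=K/K_L$, and let $\mc V$ be the space of $K_0$-finite functions on $K_L/M=K_0/(K_0\cap M)$. For $\varphi\in C^\infty(K/M)$ and $k\in K$ put $\varphi_k=\varphi(k\,\cdot)|_{K_L}$. Let $\mc T$ be the space of those $\varphi$ for which the $\varphi_k$ span a finite-dimensional subspace of $\mc V$. We call this subspace the \emph{fiber type} of $\varphi$. The space $\mc T$ is stable under $\mf g$, under $K$, and under multiplication by $C^\infty(\mc B)$. For $b=kK_L$ and $\xi\in\mf a_L$ we write $b\xi=\Ad(k)\xi$. Differentiation gives
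\begin{equation}\label{eq:derived}
 d\pi_{\lambda_j}(X)=d\pi_{\eta_j}(X)+i\langle b\xi_j,X\rangle,\qquad X\in\mf g .
\end{equation}

\begin{lemma}\label{la:bound}
For $\varphi\in\mc T$ we have $\|\psi_j[\varphi]\|_{L^2(\X)}\leq C\|\varphi\|_{L^2(K)}$, where $C$ depends on the fiber type but not on $j$.
\end{lemma}
\begin{proof}
Let $\mc P^0$ denote the Poisson transforms of $L_0$. Both $\mc P^0_{-\eta_j}$ and $\mc P^0_{\ov\eta_j}$ map $\mc V$ into the same joint eigenspace, and Proposition~\ref{prop:poisson} applies to the second one. Hence $\mc J_j=(\mc P^0_{\ov\eta_j})^{-1}\mc P^0_{-\eta_j}$ intertwines the principal series of $L_0$ with parameters $\eta_j$ and $-\ov\eta_j$. It commutes with $K_L$ and fixes $1$. Since $\mc P^0_{\ov\eta}$ is injective too, the operators $\mc J_j$ are uniformly bounded on each $K_0$-isotypic subspace.

By induction in stages, applying $\mc J_j$ to every $\varphi_k$ gives a $(\mf g,K)$-map from $\pi_{\lambda_j}$ to $\pi_{-\ov\lambda_j}$. So $\int_K\langle\mc J_j\varphi_k,\varphi'_k\rangle\,dk$ is an invariant sesquilinear form on the $K$-finite vectors of $\pi_{\lambda_j}$. This module is generated by $1$, which spans its $K$-fixed vectors. An invariant form on it is therefore determined by its value at $(1,1)$. Consequently our form equals $\langle\psi_j[\varphi],\psi_j[\varphi']\rangle$. The bound follows for $K$-finite $\varphi$, and in general by density.
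\end{proof}

\subsection{The limit form}
Let $\mc T_2$ be the analogue of $\mc T$ on $K/M\times K/M$, and put
\[
 I_j(u,\varphi\otimes\ov{\varphi'})=\int_\X u\,\psi_j[\varphi]\,\ov{\psi_j[\varphi']}\,d\vol .
\]
Expansion into $K$-types in both variables preserves a given fiber type. By Lemma~\ref{la:bound}, $I_j$ thus extends to $C(\X)\times\mc T_2$, with $|I_j(u,\Psi)|\leq C\|u\|_\infty\|\Psi\|_{C^m}$ for a fixed $m$ and a constant $C$ depending only on the fiber type. We may assume that $I_j$ converges pointwise to a form $I$.

Let $D^j_X=d\pi_{\eta_j}(X)\otimes1+1\otimes d\pi_{\ov\eta_j}(X)$, and let $D_X$ be the limit operator. Invariance of $\vol$ and \eqref{eq:derived} give, for smooth $u$,
\begin{equation}\label{eq:basic}
 I_j(Xu,\Psi)+I_j(u,D^j_X\Psi)+iI_j\big(u,\langle b\xi_j-b'\xi_j,X\rangle\Psi\big)=0 .
\end{equation}

\begin{lemma}\label{la:local}
If $\chi\in C^\infty(\mc B\times\mc B)$ vanishes on the diagonal, then $I(u,\chi\Psi)=0$.
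\end{lemma}
\begin{proof}
It suffices to write $\chi=\langle b\xi_j-b'\xi_j,Y_j(b,b')\rangle$ with $Y_j\to0$ in $C^\infty(\mc B\times\mc B,\mf g)$. Indeed, we can then expand $Y_j=\sum_iY_j^iX_i$ in a basis of $\mf g$ and apply \eqref{eq:basic} to $X_i$ and $Y_j^i\Psi$.

Let $\varrho$ be the representation of $G$ on $\bigwedge^d\mf g$, where $d=\dim\mf n_Q$. For a weight $\gamma$ of $\mf a_L$ let $\pr_\gamma$ be the projection onto the weight space, and put $\pr_\gamma(b)=\varrho(k)\pr_\gamma\varrho(k)^{-1}$. Let $\gamma_0$ be the weight of the line $\bigwedge^d\mf n_Q$. This line is the whole weight space, and \eqref{eq:large} gives $(\gamma_0-\gamma)(\xi_j)\to\infty$ for every other weight $\gamma$. With $p=\pr_{\gamma_0}$ we have
\[
 p(b)\big(1-p(b')\big)=\sum_{\gamma\neq\gamma_0}\frac{p(b)\,d\varrho(b\xi_j-b'\xi_j)\pr_\gamma(b')}{(\gamma_0-\gamma)(\xi_j)},
\]
and there is a similar formula for $(1-p(b))p(b')$. The matrix entries of the difference $p(b)-p(b')$ of these two expressions therefore have the required form. They generate the ideal of the diagonal, because $b\mapsto p(b)$ is an embedding of $\mc B$.
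\end{proof}

We can now construct the lift.
\begin{proposition}\label{prop:lift}
There are $\sigma$, $v$ and $\Phi$ as in Theorem~\ref{thm:rigidity} such that $\mu(u)=\langle\Phi(u)v,v\rangle$ is $A_L$-invariant and projects to $\lim|\psi_j|^2\vol$.
\end{proposition}
\begin{proof}
Functions of a fixed fiber type are the smooth sections of a vector bundle of finite rank over $\mc B$. By Lemma~\ref{la:local}, $I(u,\Psi)$ depends only on the restriction of the section $\Psi$ to the diagonal. Moreover,
\[
 I(u,|\chi|^2\varphi\otimes\ov\varphi)=I(u,\chi\varphi\otimes\ov{\chi\varphi})\geq0\qquad\text{for }u\geq0,\ \chi\in C^\infty(\mc B).
\]
So $I$ is a measure on $\X\times\mc B$ with values in the positive semidefinite forms on the fibers. It is invariant under the diagonal action of $K$, hence induced from the fiber over $eK_L$:
\begin{equation}\label{eq:induced}
 I(u,\varphi\otimes\ov{\varphi'})=\int_K\Phi(k^{-1}\cdot u;\varphi_k,\varphi'_k)\,dk .
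\end{equation}
Here $\Phi(u;\cdot,\cdot)$ is a sesquilinear form on $\mc V$, positive semidefinite for $u\geq0$, and $\Phi$ is $K_L$-invariant. Taking $\varphi=\varphi'=1$ shows that $\mu=\Phi(\cdot;1,1)$ is a probability measure which projects to $\lim|\psi_j|^2\vol$.

Next let $X(b)\in\Ad(k)\mf l$ depend smoothly on $b=kK_L$. Near the diagonal write $b'=\exp(Y)b$, where $Y=Y(b,b')\in\mf k$ is smooth and vanishes on the diagonal. Then $b'\xi-b\xi=E(Y)[Y,b\xi]$ for $\xi\in\mf a_L$, where $E(Y)=(e^{\ad Y}-1)/\ad Y$. Put $\tilde X(b,b')=(E(Y)^{\mathsf t})^{-1}X(b)$, with the transpose taken for the Killing form, and multiply it by a cutoff equal to $1$ near the diagonal. Then $\tilde X(b,b)=X(b)$, and $\langle b'\xi-b\xi,\tilde X\rangle$ is the cutoff times
\[
 \langle[Y,b\xi],X(b)\rangle=\langle Y,[b\xi,X(b)]\rangle=0 .
\]
Write $\tilde X=\sum_i\tilde X^iX_i$, apply \eqref{eq:basic} to $X_i$ and $\tilde X^i\Psi$, and sum over $i$. The unbounded term drops out, and in the limit
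\begin{equation}\label{eq:algebroid}
 \sum_iI(X_iu,\tilde X^i\Psi)+\sum_iI(u,\tilde X^iD_{X_i}\Psi)+I(u,\kappa\Psi)=0,
\end{equation}
where $\kappa\in C^\infty(\mc B\times\mc B)$ collects the derivatives of the $\tilde X^i$.

Restriction of functions from $G$ to $L$ turns $\pi_\eta$ into an action $\tau$ of $\mf l$ on $\mc V$. On $\mf l_0$ this is the principal series with parameter $\eta$, and $\mf a_L$ acts by scalars. Insert \eqref{eq:induced} into \eqref{eq:algebroid} with $\Psi=\varphi\otimes\ov{\varphi'}$. The resulting integrand is continuous in $b$. It is also $C^\infty(\mc B)$-linear in $\varphi$, since $X(b)$ fixes the point $b$. So it vanishes identically. At $k=e$ we obtain, for all $X\in\mf l$ and $v_1,v_2\in\mc V$,
\[
 \Phi(Xu;v_1,v_2)+\Phi(u;\tau(X)v_1,v_2)+\Phi(u;v_1,\tau(X)v_2)=c(X)\Phi(u;v_1,v_2)
\]
with a constant $c(X)$. As $\Phi\neq0$, the map $c$ is a character of $\mf l$, and it vanishes on $\mf l_0$. For $X\in\mf a_L$ the identity says that $\mu(Xu)$ is a fixed multiple of $\mu(u)$. The choice $u=1$ shows that the multiple is zero. Thus $\mu$ is $A_L$-invariant.

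The form $\Phi(1;\cdot,\cdot)$ is $(\mf l_0,K_0)$-invariant. The quotient of $\mc V$ by its radical is a unitary Harish-Chandra module, so it integrates to a unitary representation of $L_0$. By positivity, $\Phi(u;\cdot,\cdot)$ is given by a bounded operator $\Phi(u)$. The displayed identity extends from $K_0$-finite vectors to smooth vectors and integrates to the $L_0$-equivariance of $\Phi$. The class $v$ of $1$ spans the $K_0$-fixed vectors, so its matrix coefficient is an elementary spherical function. The same is true of the restriction of this function to $L_1$. Hence $v$ generates an irreducible representation $\sigma$ of $L_1$, and we compress $\Phi$ to it.
\end{proof}

\section{Spherical representations in covariant systems}
In this section we extract dynamical information from the presence of $\sigma$ in a covariant system.

\begin{lemma}\label{la:rellich}
Let $Q_1$ be a proper parabolic subgroup of $L_1$ with unipotent radical $N_1$, and let $\tau$ be a unitary representation of $Q_1$. If $\Ind_{Q_1}^{L_1}\tau$ contains an irreducible spherical representation, then $\tau$ has a non-zero $N_1$-fixed vector.
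\end{lemma}
\begin{proof}
Let $f$ be the spherical vector. It is a smooth vector, hence a smooth function on $L_1$. The value $w=f(e)$ is non-zero, since $L_1=(K\cap L_1)Q_1$, and it is a smooth vector for $\tau$.

Let $\mf a_1$ be the split center of the Levi algebra $\mf q_1\cap\theta\mf q_1$. Choose an orthonormal basis $(X_i)$ of $\mf n_1$ consisting of $\mf a_1$-weight vectors, with weights $\alpha_i$, and put $\rho_1=\frac12\sum\alpha_i\in\mf a_1$. Let $\Omega$ and $\Omega'$ be the Casimir elements of $\mf l_1$ and of the Levi algebra. Since $X_i+\theta X_i\in\mf k$, we have
\[
 \Omega=\Omega'-\sum_i(X_i\,\theta X_i+\theta X_i\,X_i)\equiv\Omega'-2\rho_1+2\sum_iX_i^2\mod U(\mf l_1)(\mf k\cap\mf l_1).
\]
Evaluation at $e$ intertwines the action of $Q_1$ with $e^{\rho_1}\otimes\tau$, and this twist turns $\Omega'-2\rho_1$ into $\Omega'-\|\rho_1\|^2$. As $f$ is an eigenvector of $\Omega$, the vector $w$ is an eigenvector of the symmetric operator $D=d\tau(\Omega')+2\sum_id\tau(X_i)^2$. Choose $Y\in\mf a_1$ with all $\alpha_i(Y)>0$. Then
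\[
 0=\langle[d\tau(Y),D]w,w\rangle=-4\sum_i\alpha_i(Y)\|d\tau(X_i)w\|^2 ,
\]
so $w$ is fixed by $N_1$.
\end{proof}

\begin{definition}
Let $H\leq L_1$ be closed and connected. An ergodic $H$-quasi-invariant probability measure $P$ on $\E$ is \emph{Zariski dense} for $H$ if the following holds for every $d$. Whenever $\nu\mapsto m_\nu\in\Prob(\PP(\bigwedge^d\mf g))$ is measurable and \emph{equivariant}, i.e.\ $m_{\nu h}=\Ad(h^{-1})m_\nu$ almost everywhere for each $h\in H$, almost every $m_\nu$ is $H$-invariant.
\end{definition}
In particular, an equivariant family of finite sets of subspaces of $\mf g$ then consists of $H$-invariant subspaces.

\begin{proposition}\label{prop:dichotomy}
Let $\E_0\subseteq\E$ be an $L_1$-invariant Borel set, and suppose that some $L_1$-system over $\E_0$ contains an irreducible spherical representation $\sigma$. Then one of the following holds.
\begin{enumerate}[(a)]
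\item The set $\E_0$ carries a probability measure which is invariant under a non-trivial connected unipotent subgroup of $L_1$.
\item The set $\E_0$ carries a measure which is Zariski dense for a connected non-compact reductive subgroup $H\leq L_1$ with compact center.
\end{enumerate}
\end{proposition}
\begin{proof}
Consider the pairs $(H,\tau)$ in which $H\leq L_1$ is the identity component of an algebraic subgroup, $\tau$ is an $H$-system over $\E_0$, and $\sigma\subseteq\Ind_H^{L_1}\tau$. Choose one with $\dim H$ minimal. If a direct integral contains $\sigma$, then so do its components on a set of positive measure. We may therefore assume that the measure class $P$ of $\tau$ is ergodic.

We claim that $P$ is Zariski dense. The action of $H$ on the probability measures on a real projective space has locally closed orbits, and its stabilizers are algebraic up to finite index \cite[Section 3.2]{Zim84}. By ergodicity, an equivariant map $\nu\mapsto m_\nu$ takes its values in a single orbit $H'\backslash H$. Then $\tau$ is induced from $H'$. So it is contained in a system induced from the identity component of $H'$. Minimality gives $H'=H$, which proves the claim.

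Suppose that $H$ lies in a proper parabolic subgroup $Q_1$ of $L_1$. By Lemma~\ref{la:rellich}, the system $\Ind_H^{Q_1}\tau$ has a unit vector fixed by $N_1$. Its spectral measure gives (a). Otherwise $H$ is non-trivial, and by the Borel--Tits theorem it is reductive with compact center. It is not compact, because for compact $H$ the system $\tau$ is contained in a system induced from the trivial group. This gives (b).
\end{proof}

\section{Zariski dense families of invariant measures}
Throughout this section $H$ and $P$ are as in Proposition~\ref{prop:dichotomy}(b). Let $H^+$ be the product of the non-compact simple factors of $H$, and let $Z$ be the identity component of the centralizer of $H^+$ in $G$. Write $\mf g=\mf z\oplus\mf r$, where $\mf r$ is the sum of the non-trivial irreducible $H^+$-submodules. Both summands are invariant under $H$ and $a_t$, and $H$ acts on $Z$ through a compact group. By Furstenberg's lemma \cite[Section 3.2]{Zim84} there is no $H^+$-invariant probability measure on $\PP(\mf r)$. Our aim is the following theorem.

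\begin{theorem}\label{thm:dense}
Either $P$-almost every $\nu$ is invariant under a non-trivial unipotent one-parameter subgroup, or $P$-almost every $\nu$ gives positive mass to a $Z$-orbit.
\end{theorem}
Both properties are $H$-invariant. By ergodicity we may assume for the rest of the section that
\begin{equation}\label{eq:standing}
 \text{almost no $\nu$ is invariant under a non-trivial unipotent one-parameter subgroup.}
\end{equation}

\subsection{A reversible random walk}
Let $\kappa$ be the normalized Haar measure on a compact symmetric neighborhood of $e$ in $H$. The involution $(\nu,h)\mapsto(\nu h,h^{-1})$ preserves the class of $P\otimes\kappa$. So the minimum of $P\otimes\kappa$ and its image is an equivalent finite measure which is invariant under the involution. We normalize it, replace $P$ by its first marginal, and write it as $dP(\nu)\,d\kappa_\nu(h)$.

Moving from $\nu$ to $\nu h$, where $h$ has law $\kappa_\nu$, defines a reversible Markov chain with stationary measure $P$. Start with $\nu_0$ of law $P$ and run two independent copies, the \emph{future} $(l_n)_{n\geq0}$ and the \emph{past} $(l_n)_{n\leq0}$. Here $l_0=e$, and the position at time $n$ is $\nu_n=\nu_0l_n$. Let $(\Omega,\mathbf P)$ be the resulting space of paths $\omega$. By reversibility the shift $T$ preserves $\mathbf P$, and it is ergodic because $P$ is. A family which is equivariant along almost every step is equivariant under $H$, since a subgroup of positive measure equals $H$. We put $R_n=\Ad(l_n^{-1})$.

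\begin{lemma}\label{la:directions}
Let $\mf w\subseteq\mf g$ be an irreducible $H$-submodule. There is a measurable splitting $\mf w=\mf v(\omega)\oplus\mf s(\omega)$ with the following properties.
\begin{enumerate}[(i)]
\item The space $\mf v$ depends only on $\nu_0$ and the past, and $\mf s$ depends only on $\nu_0$ and the future. Moreover, $R_n\mf v(\omega)=\mf v(T^n\omega)$.
\item There are compact sets $C\subseteq\E$ of measure arbitrarily close to $1$ such that almost surely every limit point of $R_n|_{\mf w}/\|R_n|_{\mf w}\|$, as $n\to\infty$ with $\nu_n\in C$, has kernel $\mf s(\omega)$.
\item If $\mf w\subseteq\mf r$, then $\mf s\neq0$, and $\|R_n|_{\mf w}\|\to\infty$ as $n\to\infty$ with $\nu_n\in C$. Conditionally on almost every $\nu_0$, each non-zero vector lies in $\mf s$ with probability zero. In particular, the conditional law of $\mf s$ has no atoms.
\end{enumerate}
\end{lemma}
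\begin{proof}
All operators are restricted to $\mf w$. The measurable maps $\E\to\Prob(\PP(\mf w))$ form a weak-$*$ compact convex set. Hence there is a family $\zeta_\nu$ with $\zeta_\nu=\int\Ad(h)\zeta_{\nu h}\,d\kappa_\nu(h)$.

We claim that almost every $\zeta_\nu$ is \emph{proper}, i.e.\ gives no mass to proper subspaces. Let $d$ be the least dimension of subspaces charged by $\zeta_\nu$ for a set of $\nu$ of positive measure. The largest mass of a $d$-dimensional subspace is a subharmonic function of $\nu$, so it is a positive constant. It is attained on a finite set $\mc W(\nu)$ of subspaces, and $\Ad(h^{-1})\mc W(\nu)\subseteq\mc W(\nu h)$ for almost every step. By reversibility this is an equality. Zariski density and irreducibility give $d=\dim\mf w$.

The martingale $\Ad(l_{-n})\zeta_{\nu_{-n}}$ converges to a measure $\zeta_\omega$ whose conditional expectation given $\nu_0$ is $\zeta_{\nu_0}$. Let $\mf v(\omega)$ be the span of its support. It is equivariant by construction. Let $C$ be a compact set on which $\zeta_\nu$ is proper and depends continuously on $\nu$. If $A^-$ is a limit point of $\Ad(l_{-n})/\|\Ad(l_{-n})\|$ along $\nu_{-n}\in C$, then $\zeta_\omega=A^-\zeta'$ with $\zeta'$ proper. So $A^-$ has image $\mf v(\omega)$.

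The same argument, applied to the dual module $\mf w^*$ and the future, gives a proper family $\zeta^*_\nu$ and a subspace $\mf v^*(\omega)\subseteq\mf w^*$. Let $\mf s(\omega)$ be the annihilator of $\mf v^*(\omega)$. After shrinking $C$ we obtain (ii). If a fixed vector $w\neq0$ were in $\mf s$ with positive conditional probability, then $\zeta^*_{\nu_0}$ would charge the hyperplane $w^\perp$, which is impossible.

By ergodicity $r=\operatorname{codim}\mf s$ is constant. Let $s_1\geq s_2\geq\cdots$ be the singular values of $R_n$. By (ii), $s_1/s_r$ is bounded in probability and $s_{r+1}/s_1$ tends to zero in probability. Since $\Ad(l_{-n})=R_n\circ T^{-n}$ has the same law as $R_n$, we also get $\dim\mf v=r$. By conditional independence and properness, $\mf v\not\subseteq\mf s$ almost surely. With probability as close to $1$ as we wish, there are infinitely many $n$ such that $\nu_n,\nu_{-n}\in C$ and the ratio $s_1/s_r$ of the product $R_n\Ad(l_{-n})=R_{2n}\circ T^{-n}$ is below a fixed bound. Along these $n$ take limit points $A^+$ and $A^-$ of the two normalized factors. Then $A^+A^-\neq0$, so it has rank at least $r$. Hence $\mf v\cap\mf s=0$.

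Finally let $\mf w\subseteq\mf r$, and note that $\det R_n=1$. Suppose that $\mf s=0$. Then $R_n$ and $R_n^{-1}$ are bounded in probability. Convergence of the martingale $\Ad(l_n)\zeta_{\nu_n}$ then implies that the distance between $\zeta_{\nu_n}$ and $\Ad(l_n^{-1}l_{n+1})\zeta_{\nu_{n+1}}$ tends to zero in probability. By stationarity this distance is zero. So $\zeta_\nu$ is equivariant and therefore $H$-invariant, which is impossible on $\PP(\mf r)$. Thus $\mf s\neq0$, and (ii) together with $\det R_n=1$ gives $\|R_n\|\to\infty$ along $\nu_n\in C$.
\end{proof}

\begin{lemma}\label{la:expansion}
For almost every $\nu_0$ and almost every choice of $d=\dim\mf g$ independent futures $(l_n^{(i)})$ there is $c>0$ such that $\max_i\|R_n^{(i)}w\|\geq e^{cn}\|w\|$ for all large $n$ and all $w\in\mf r$.
\end{lemma}
\begin{proof}
Let $\mf w\subseteq\mf r$ be irreducible. The sequence $\log|\det(R_n|_{\mf v})|$ is the Birkhoff sum of a bounded function, and it tends to $+\infty$ along $\nu_n\in C$. By Atkinson's recurrence theorem \cite{Atk76} its mean is positive. So the top Lyapunov exponent on $\mf w$ is positive, and by Lemma~\ref{la:directions}(ii) every vector outside $\mf s$ has this exponent.

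Let $\mf r^{\leq0}(\omega)$ be the space of vectors in $\mf r$ with non-positive exponent. By Lemma~\ref{la:directions}(iii) a given non-zero vector lies in it with conditional probability zero. Intersecting with an independent copy of $\mf r^{\leq0}$ thus almost surely lowers the dimension of any non-zero subspace. So $d$ independent copies have trivial intersection. Every unit vector then has distance at least some $\delta>0$ from one of them, and the claim follows from the theorem of Oseledets.
\end{proof}

\subsection{Leafwise measures along $U^\pm$}
\begin{proposition}\label{prop:leafwise}
For almost every $\nu$ and $\nu$-almost every $x$, the measures $\nu_x^{U^\pm}$ are carried by $U^\pm\cap Z$.
\end{proposition}
\begin{proof}
Let $U$ be one of the two groups. Let $\exp\mf u'$ be the smallest connected $a_t$-normalized subgroup of $U$ that carries $\nu_x^U$. It is constant along $a_t$-orbits, so it depends only on $\nu$, and it is equivariant in $\nu$. By Zariski density and ergodicity, $\mf u'$ is a fixed $H$-invariant subalgebra. Suppose that $\mf u'\not\subseteq\mf z$. We will contradict \eqref{eq:standing}.

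Decompose $\mf u'=\bigoplus_i\mf w_i$ into irreducible $H$-modules on which $a_t$ acts by scalars, and write $\mf w_i=\mf v_i\oplus\mf s_i$ as in Lemma~\ref{la:directions}. For a set $I$ of indices put
\[
 \mf v_I=\bigoplus_{i\in I}\mf v_i,\qquad \mf s_I=\bigoplus_{i\in I}\mf s_i\oplus\bigoplus_{i\notin I}\mf w_i .
\]
If $\mf v_I(\omega)$ is a subalgebra, let $m_I(\omega,x)$ be the leafwise measure of $\nu_0$ at $x$ along $\exp\mf v_I(\omega)$. Otherwise put $m_I(\omega,x)=\delta_e$. We regard $m_I$ as a Radon measure on $U$, normalized by means of a fixed bump function at $e$. It does not depend on the future.

Choose $t_n(\omega)\in\R$ such that the automorphism $A_n=\Ad(l_na_{t_n})^{-1}$ of $\mf u'$ has norm one. We use the same letter for a homomorphism of nilpotent Lie algebras and for the corresponding homomorphism of groups. Because $t_n$ depends only on $\omega$, each map
\[
 \Theta_n(\omega,x)=(T^n\omega,\,xl_na_{t_n})
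\]
preserves the measure $d\mathbf P(\omega)\,d\nu_0(x)$. By (L3) we have $m_I\circ\Theta_n\propto(A_n)_*m_I$ almost everywhere.

Given $(\nu_0,x)$, choose $u_1,u_2,\ldots\in U$ independently of each other and of the path, with a law equivalent to $(\nu_0)_x^U$. Put $u_0=e$. Almost surely finitely many of the $\log u_k$ generate $\mf u'$ as an $a_t$-invariant Lie algebra. By (L2), the law of $(\omega,xu_k)$ is absolutely continuous with respect to that of $(\omega,x)$.

By Lusin's theorem there are compact sets $\mc K\subseteq\Omega\times\X$ of measure close to $1$ with the following properties:
\begin{itemize}
\item all $\mf v_I$, all $m_I$, and the indicator functions of the events that $\mf v_I$ is a subalgebra are continuous on $\mc K$;
\item (L1) holds on $\mc K$ for all $m_I$;
\item on $\mc K$ the measure $\nu_0$ lies in a set $C$ as in Lemma~\ref{la:directions} for all $\mf w_i$.
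\end{itemize}
Given $k_0$ and $\varepsilon>0$, we can choose $\mc K$ so that for every $n$ the event
\begin{equation}\label{eq:good}
 \Theta_n(\omega,xu_k)\in\mc K\qquad\text{for }0\leq k\leq k_0
\end{equation}
has probability at least $1-\varepsilon$. It then occurs infinitely often with probability at least $1-\varepsilon$. So almost surely, for every $k_0$ there is some $\mc K$ for which \eqref{eq:good} holds infinitely often.

Take $k_0$ so large that $\log u_1,\ldots,\log u_{k_0}$ generate $\mf u'$ in the above sense. Pass to a subsequence of the times \eqref{eq:good} along which $A_n\to A$ and $\Theta_n(\omega,x)\to(\omega_*,y)$. Then $A$ is a non-zero endomorphism of the Lie algebra $\mf u'$. Let $I$ be the set of $i$ with $A|_{\mf w_i}\neq0$. By Lemma~\ref{la:directions}(ii) we have $\ker A=\mf s_I(\omega)$. The norm of $R_n$ tends to infinity on the $\mf w_i\subseteq\mf r$, of which there is at least one, while it stays bounded on $\mf z$. Hence $\mf w_i\subseteq\mf r$ for all $i\in I$.

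Since $A_n\mf v_I(\omega)=\mf v_I(T^n\omega)$, the map $A$ sends $\mf v_I(\omega)$ isomorphically onto $\mf v_I(\omega_*)=A\mf u'$. The latter is a subalgebra. By continuity so is $\mf v_I(T^n\omega)$ for large $n$, and hence so is $\mf v_I(\omega)$. The projection $p$ of $\mf u'$ onto $\mf v_I(\omega)$ along $\mf s_I(\omega)$ is therefore a Lie algebra homomorphism. It commutes with $a_t$ and satisfies $Ap=A$.

Now $\Theta_n(\omega,xu_k)\to(\omega_*,yA(u_k))\in\mc K$, and continuity gives $m_I(\omega_*,yA(u_k))\propto A_*m_I(\omega,xu_k)$. Applying (L1) at $\omega_*$ and pulling back by $A$, we obtain
\begin{equation}\label{eq:shift}
 m_I(\omega,xu_k)\propto p(u_k)^{-1}\,m_I(\omega,x),\qquad 1\leq k\leq k_0 .
\end{equation}

Fix typical $\nu_0$, past, $x$ and $(u_k)$, and let the future vary. For some $I$, relation \eqref{eq:shift} holds on a set of futures of positive probability. By Lemma~\ref{la:directions}(iii) this set contains two futures with different $\mf s_I$, and hence with different projections $p\neq p'$. By the choice of $k_0$ we have $p(u_k)\neq p'(u_k)$ for some $k\leq k_0$. The measures in \eqref{eq:shift} are the same for both futures. So $m_I(\omega,x)$ is invariant up to a scalar under a non-trivial left translation. Lemma~\ref{la:projective} now contradicts \eqref{eq:standing}.
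\end{proof}

\subsection{Vanishing of the fiber entropy}
\begin{proposition}\label{prop:entropy}
The cocycle $(l_n)$ with sample measures $\nu_0$ has zero fiber entropy.
\end{proposition}
\begin{proof}
By Proposition~\ref{prop:leafwise} and (L1), there are compact sets $\mc K_1\subseteq\mc K_2\subseteq\cdots$ in $\E\times\X$ whose union has full measure for $dP(\nu)\,d\nu(y)$, and such that
\begin{equation}\label{eq:transient}
 (\nu,y),(\nu,y\exp w)\in\mc K_i\ \text{ and }\ w\in\mf u^+\cup\mf u^-\quad\Longrightarrow\quad w\in\mf z .
\end{equation}
By Egorov's theorem there are a set $C\subseteq\E$ of positive measure and $\varepsilon_i\to0$ such that $\nu\{y\mid(\nu,y)\in\mc K_i\}\geq1-\varepsilon_i$ for all $\nu\in C$. Fix a typical $\omega$. From now on $n$ runs through the infinitely many positive times with $\nu_n\in C$. The space $\mf g^{<0}(\omega)$ is $a_t$-invariant, lies in $\mf r$, and consists of nilpotent elements.

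We claim the following for every $a_t$-invariant subspace $\mf s\subseteq\mf g^{<0}(\omega)$. There is a $\nu_0$-conull set $\X'$ such that $x,x\exp w\in\X'$ and $w\in\mf s$ imply $[X_0,w]=0$. We argue by induction on $\dim\mf s$, and we may assume that $\ad X_0$ has a non-zero eigenvalue on $\mf s$. By symmetry let this eigenvalue be negative.

Since $R_n|_{\mf s}\to0$, for large $n$ there is $t_n>0$ such that $A_n=\Ad(l_na_{t_n})^{-1}|_{\mf s}$ has norm one. Pass to a subsequence along which $A_n\to A\neq0$. The map $A$ commutes with $a_t$ and vanishes on the eigenspaces of $\ad X_0$ with non-negative eigenvalue. Hence $A\mf s\subseteq\mf u^-\cap\mf r$.

Let $f_{i,n}(x)$ be the indicator function of the event $(\nu_n,xl_na_{t_n})\in\mc K_i$. Its $\nu_0$-integral is at least $1-\varepsilon_i$. By the theorem of Koml\'os \cite{Kom67} and a diagonal argument, there is a further subsequence along which the Ces\`aro means of $f_{i,n}$ converge almost everywhere, for every $i$, to a function $f_i$. On a conull set the $f_i$ increase to $1$. If $x$ and $x\exp w$ lie in this set, choose $i$ such that $f_i>\frac12$ at both points. Then $f_{i,n}(x)=f_{i,n}(x\exp w)=1$ for infinitely many $n$. In the limit we find two points $(\nu,y)$ and $(\nu,y\exp Aw)$ of $\mc K_i$. By \eqref{eq:transient}, $Aw\in\mf z\cap\mf r=0$. The induction hypothesis for $\ker A$ now proves the claim.

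Take $\mf s=\mf g^{<0}(\omega)$, and shrink $\X'$ so that it consists of points that are generic for $\nu_0$ under $a_t$. If $x$ and $x\exp w$ lie in $\X'$, where $w\in\mf s$, then $\exp w$ commutes with $a_t$. Hence $\nu_0\exp w=\nu_0$. The stabilizer of $\nu_0$ is closed and, by \eqref{eq:standing}, contains no unipotent one-parameter subgroup. So it does not contain $\exp w$ for any sufficiently small nilpotent $w\neq0$. Thus $\X'$ meets every stable manifold in a discrete set, and Proposition~\ref{prop:LY} applies.
\end{proof}

\subsection{Averaging over scales}
\begin{proof}[Proof of Theorem~\ref{thm:dense}]
Suppose that, in addition to \eqref{eq:standing}, almost every $\nu$ gives zero mass to all $Z$-orbits. We will construct an equivariant family of probability measures on $\PP(\mf r)$. By Zariski density these measures are $H$-invariant, which is a contradiction.

Choose a small $\delta>0$ and a small neighborhood $B_Z$ of $e$ in $Z$ that is invariant under conjugation by $H$. For $t\geq0$ put
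\[
 B_t=\{\exp(w)z\mid w\in\mf r,\ \|w\|\leq\delta e^{-t},\ z\in B_Z\},\qquad S_\nu(t)=-\int\log\nu(xB_t)\,d\nu(x).
\]
We choose $\delta$ and $B_Z$ so small that $(w,z)\mapsto x\exp(w)z$ is injective on the parameter set of $B_0$ for every $x\in\X$. The function $S_\nu$ is finite and non-decreasing.

We first show that $S_\nu(t)=o(t)$ for almost every $\nu$. Choose $t_0$ such that $h^{-1}B_{t_0}h\subseteq B_0$ for all $h\in\supp\kappa$. Let $\mc Q$ be a finite partition of $\X$ with $\mc Q(x)\subseteq xB_{t_0}$ for all $x$. Suppose that $x'=x\exp(w)z$ lies in the same atom of $\bigvee_{m\leq n}\mc Ql_m^{-1}$ as $x$. Induction on $m$ and uniqueness of the coordinates give $\|R_mw\|\leq\delta e^{-t_0}$ for all $m\leq n$. Let $\mc Q_n$ be the common refinement of these partitions for $\dim\mf g$ independent futures starting at $\nu$. Lemma~\ref{la:expansion} gives $\mc Q_n(x)\subseteq xB_{cn}$ for large $n$. By Proposition~\ref{prop:entropy},
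\[
 S_\nu(cn)\leq\mathrm H_\nu(\mc Q_n)\leq\sum_i\mathrm H_\nu\Big(\bigvee_{m\leq n}\mc Q(l_m^{(i)})^{-1}\Big)=o(n).
\]

Now choose $x$ according to $\nu$, and then choose $x\exp(w)z$ according to $\nu$ conditioned on $xB_t$. Almost surely $w\neq0$. Let $m_{\nu,t}$ be the law of $[w]\in\PP(\mf r)$. For $h\in H$ the measure $\Ad(h)m_{\nu h,t}$ is obtained in the same way, with $hB_th^{-1}$ in place of $B_t$. There is $s=s(h)$ such that both sets lie between $B_{t+s}$ and $B_{t-s}$ for $t\geq s$. The total variation distance of the two measures is therefore at most
\[
 2\int\Big(1-\frac{\nu(xB_{t+s})}{\nu(xB_{t-s})}\Big)d\nu(x)\leq2\big(S_\nu(t+s)-S_\nu(t-s)\big).
\]
The average of the right-hand side over $t\in[s,n]$ is $O(S_\nu(n+s)/n)$, which tends to zero. So every weak-$*$ accumulation point of the maps $\nu\mapsto\frac1n\int_0^nm_{\nu,t}\,dt$ is an equivariant family of probability measures on $\PP(\mf r)$.
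\end{proof}

\section{Main Theorem}
We now combine the previous two sections and derive the results of the introduction.
\begin{theorem}\label{thm:main}
Let $L_1$, $\sigma$, $v$ and $\Phi$ be as in Theorem~\ref{thm:rigidity}, and suppose that $\mu(u)=\langle\Phi(u)v,v\rangle$ is $A_L$-invariant. Then the restriction of $\mu$ to $\X\setminus\mc S$ is a multiple of $\vol$.
\end{theorem}
\begin{proof}
Let $\E_0$ be the set of all $\nu\in\E\setminus\{\vol\}$ with $\nu(\mc S)=0$. This is an $L_1$-invariant Borel set. Every ergodic measure gives $\mc S$ mass $0$ or $1$. So we have to show that the ergodic decomposition of $\mu$ does not charge $\E_0$. Suppose that it does.

Dilate $\Phi$ to an $L_1$-system $\mathsf P$ over $\X$. Let $\X_0$ be the set of points that are generic under $a_t$ for a measure in $\E_0$. This set is Borel and $L_1$-invariant, and the natural map $\X_0\to\E_0$ is equivariant. We have $\|\mathsf P(\X_0)v\|^2=\mu(\X_0)>0$, and $\mathsf P(\X_0)$ commutes with $L_1$. So the range of $\mathsf P(\X_0)$ is an $L_1$-system over $\E_0$ that contains $\sigma$. We go through the alternatives of Proposition~\ref{prop:dichotomy} and Theorem~\ref{thm:dense}.

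\emph{Case 1: $\E_0$ carries a probability measure invariant under a non-trivial connected unipotent group $J\leq L_1$.} Its barycenter $\mu'$ is invariant under $a_t$ and $J$, and $\mu'(\mc S)=0$. By Lemma~\ref{la:ratner}, almost every $x$ with $F_x\neq G$ lies in $\mc S$. Hence $F_x=G$ almost everywhere, and $\mu'=\vol$. This is impossible, because $\vol$ is ergodic and does not belong to $\E_0$.

In the other two cases $\E_0$ carries a measure $P$ which is Zariski dense for $H$.

\emph{Case 2: almost every $\nu$ has a unipotent invariance.} Let $J(\nu)$ be generated by all unipotent one-parameter subgroups that preserve $\nu$. It is normalized by $a_t$. By Lemma~\ref{la:ratner} and ergodicity of $\nu$, the groups $F_x$ associated with $J(\nu)$ agree $\nu$-almost everywhere with a single group $F(\nu)$, and $A_L\leq N^1(F(\nu))$. We have $F(\nu)\neq G$, since $\nu\neq\vol$. The family $F(\nu)$ is equivariant. By Zariski density $H$ normalizes $F(\nu)$, so $H^+\leq N^1(F(\nu))$. Thus $\nu(\mc S)=1$, which is a contradiction.

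\emph{Case 3: almost every $\nu$ charges an orbit $x_0Z$.} Since $a_t\in Z$, this orbit has full measure. Let $\Lambda$ be the stabilizer of $x_0$ in $Z$, and let $Z'$ be the centralizer of $\Lambda$ in $G$. Then $H^+\leq Z'$, and $x_0Z'$ is compact by \cite[Lemma 1.14]{Rag72}. The map $x_0z\mapsto\Ad(z^{-1})|_{\mf z'}$ is well defined on $x_0Z$ and equivariant under $a_t$. By (R), $A_L$ centralizes $\Ad(z^{-1})\mf z'$ for $\nu$-almost every $x=x_0z$. The closure $xF_x$ of $xH^+$ lies in the compact orbit $xz^{-1}Z'z$, so $\mf f_x\subseteq\Ad(z^{-1})\mf z'$. Hence $A_L$ centralizes $F_x$. In particular $F_x\neq G$, and $N^1(F_x)$ contains $A_L$ and $H^+$. Again $\nu(\mc S)=1$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:rigidity} and \ref{thm:limits}]
Theorem~\ref{thm:rigidity} follows from Theorem~\ref{thm:main} and Lemma~\ref{la:reductive}, with $\mu_{\mathrm{exc}}=\mu|_{\mc S}$. Together with Proposition~\ref{prop:lift} it gives Theorem~\ref{thm:limits}.
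\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:que}]
We may pass to a subsequence that has a type and a quantum limit. Let $xR$ be an orbit as in Lemma~\ref{la:reductive}.

(i) The reductive group $R$ has a totally geodesic orbit in $G/K$ which is a model of its symmetric space. This orbit is proper, because $R\neq G$ and $G$ has no compact factors. Since $xR$ is compact, it gives a compact totally geodesic subspace of $\Y$. This subspace is non-flat and of rank at least two, because $R$ contains commuting subgroups $A_L$ and, locally, $SL_2(\R)$. The hypothesis thus implies $\mc S=\emptyset$.

(ii) Take for $L_1$ the given factor of $G$. Then $R\supseteq L_1$. The orbits of $L_1$ are dense, as $\G$ is irreducible, so $xR=\X$. This contradicts $R\neq G$, and again $\mc S=\emptyset$.

(iii) Here $L_1=L_0$ is locally isomorphic to $SL_2(\R)$, so $R$ contains $L_0A_L\supseteq A$. As $G$ is split, the Lie algebra of $R$ is the sum of $\mf a$ and of the root spaces for a symmetric set of roots. In particular it is $\theta$-stable. So $xR$ projects to a finite union of proper compact totally geodesic subspaces, which are non-flat and of full rank. There are finitely many possibilities for the identity component of $R$, and each has finite index in its normalizer. By the last assertion of Lemma~\ref{la:reductive}, only countably many orbits $xR$ occur.
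\end{proof}

\end{document}
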